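# A Counting-Hierarchy Barrier to the Permanent-of-Gaussians Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hardness of approximate BosonSampling rests on the conjecture that estimating the permanent of most Gaussian matrices is #P-hard. We show that a proof of this conjecture by a nonadaptive reduction would collapse the counting hierarchy to $\mathsf{BPP}^{\#\mathsf P}$. The reduction may distribute its queries arbitrarily, may use any oracle in the polynomial hierarchy, and may start from a promise problem that is #P-hard only under fully adaptive reductions. This class contains all the worst-case to average-case reductions in the area that we know of. The same collapse follows from smooth reductions with any constant number of rounds, and from the analogous reductions for random circuit sampling and IQP. Hence, unless the counting hierarchy collapses, approximate permanent oracles have no nonadaptive self-corrector. Under a subexponential form of that assumption, the best known error tolerance, $\exp(-n^{\alpha})$ for every $\alpha>0$, is optimal for nonadaptive reductions.

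## 1. Introduction

Let $X$ be an $n\times n$ matrix of independent standard complex Gaussians. A *GPE oracle* takes $(X,1^k)$ and, for all but a $1/k$ fraction of $X$, returns $\operatorname{Per}X$ with relative error at most $1/k$. The Permanent-of-Gaussians Conjecture (PGC) of Aaronson and Arkhipov [AA] states that $\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}^{O}$ for every GPE oracle $O$. Together with an anticoncentration conjecture, it implies that approximate BosonSampling is classically hard unless the polynomial hierarchy collapses.

### 1.1 Previous work

Koehler and Leung [KL] recently proved the anticoncentration conjecture, in the form

$$\Pr\big[\,|\operatorname{Per}X|\le\varepsilon\sqrt{n!}\,\big]=O(n\varepsilon^2).\tag{1}$$

So PGC is the only remaining conjecture in that argument.

Over finite fields, the analogue of PGC follows from polynomial self-correction. Arora, Bhattacharyya, Manokaran and Sachdeva [ABMS] showed that approximate Gaussian permanent oracles can be *tested*. They left open whether such oracles can be *self-corrected*.

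A long line of work has improved the error tolerated by average-case hardness proofs for permanents and random circuits [AA, BFNV, Mov, BFLL, KMM, Kr]. The best result is due to Bouland, Datta, Fefferman and Hernández [BDFH]. It proves #P-hardness at error $\exp(-n^\alpha)$ times the typical value, for every $\alpha>0$. PGC asks for $\exp(-O(\log n))$.

These reductions all have the same form. They ask one batch of oracle queries and decode the answers, possibly with an NP oracle. The result is a worst-case value, or a multiplicative estimate of one. In the second case, a further adaptive reduction recovers #P from such estimates.

The known obstacles to proving PGC concern particular techniques, such as polynomial extrapolation, and [BDFH] develop ways around them. There is also a relativization barrier for approximate sampling [AC], but it does not constrain arguments that use the algebra of the permanent. To our knowledge, no unlikely complexity collapse was known to follow from a reduction proving PGC.

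### 1.2 Results

Throughout, *efficient* means polynomial time with an oracle in the polynomial hierarchy $\mathsf{PH}$. The $\mathsf{PH}$ oracle does not itself have access to any other oracle. Reductions are efficient and randomized, and have error at most $1/3$.

A language $L$ *reduces to* a promise problem $\Pi$ if one reduction, with unrestricted adaptivity, decides $L$ given any language that agrees with $\Pi$ on the promise. We call $\Pi$ *#P-hard* if a PP-complete language reduces to it. Exact computation of the permanent and multiplicative approximation of $|\operatorname{Per}A|^2$ are examples, when written as threshold problems.

A reduction to GPE must succeed with every GPE oracle. It is *nonadaptive* if it asks all its GPE queries in one round. It is *smooth* if, for every input $x$ and every GPE oracle, each query is asked with probability at most $\operatorname{poly}(|x|)$ times the Gaussian probability of its matrix. Precision conventions are in Section 6.

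The counting hierarchy is $\mathsf{CH}=\mathsf{PP}\cup\mathsf{PP}^{\mathsf{PP}}\cup\cdots$. It is generally conjectured to be infinite.

**Theorem 1.** *Suppose that a #P-hard promise problem reduces to GPE by a reduction that is either*

*(a) nonadaptive, or*

*(b) smooth, with a constant number of rounds.*

*Then $\mathsf{CH}=\mathsf{BPP}^{\#\mathsf P}$.*

A GPE oracle also gives additive estimates of $\operatorname{Per}X$ and $|\operatorname{Per}X|^2$. So the theorem covers the additive problems of [AA] and [ABMS] too.

**Corollary 2 (no self-correction).** *Unless $\mathsf{CH}=\mathsf{BPP}^{\#\mathsf P}$, no reduction of type (a) or (b) can use a GPE oracle to estimate the permanent of every $n\times n$ zero-one matrix, even to within $\pm2^n\sqrt{n!}$.*

The obstruction is not specific to permanents.

**Theorem 3.** *Fix a polynomial-time samplable ensemble of $n$-qubit circuits $C$. Write $p(C)=|\langle0^n|C|0^n\rangle|^2$, and assume $\mathbb E\,p(C)\le\operatorname{poly}(n)2^{-n}$. Theorem 1 remains true if GPE is replaced by the problem of estimating $p(C)$ to within $2^{-n}/k$ for all but a $1/k$ fraction of $C$, with smoothness measured against this ensemble.*

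This includes the ensembles in the hardness conjectures for random circuit sampling [BFNV] and IQP [BMS].

We can also locate the precision at which nonadaptive reductions stop working.

**Theorem 4.** *(a) For every $\alpha>0$, the permanent reduces nonadaptively to Gaussian permanent estimation with relative error $\exp(-n^\alpha)$ and failure probability $1/n$.*

*(b) Suppose a #P-hard promise problem reduces nonadaptively to Gaussian permanent estimation with relative error and failure probability both $\exp(-n^{o(1)})$. Then $\mathsf{PP}^{\mathsf{PP}}\subseteq\mathsf{BPTIME}(2^{\ell^c})^{\#\mathsf P}$ for every $c>0$, where $\ell$ is the input length.*

Part (a) is the dilution argument of [BDFH] combined with (1), and is included for comparison. Part (b) is new.

### 1.3 Scope

We do not refute PGC for unrestricted adaptive reductions, and we do not treat reductions whose NP oracle may query the GPE oracle. Our results also do not say that GPE or BosonSampling is easy. For unrestricted adaptivity we prove the following conditional statement.

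**Theorem 5.** *Suppose an efficient deterministic test, given $(X,1^k)$, accepts all but a $1/(3k)$ fraction of Gaussian matrices, and accepts only matrices with $|\operatorname{Per}X|\le\operatorname{poly}(n,k)\sqrt{n!}$. Then PGC, with no restriction on the reduction, implies $\mathsf{CH}=\mathsf{BPP}^{\#\mathsf P}$.*

We do not know whether such a test exists.

### 1.4 The idea

Suppose a normalized GapP function is exponentially close to the characteristic function of a language. Then a counting machine can absorb queries to that language at no cost. This is why AWPP and BQP are low for PP [FR]. If a PP-complete language had such a representation, the counting hierarchy would collapse; see [Y] for a related use of this implication.

The value $y=|\operatorname{Per}X|^2/n!$ is essentially a normalized GapP function, and the oracle reports it only to inverse-polynomial accuracy. We would therefore like to replace the oracle by low-degree polynomials in $y$. The difficulty is that $y$ is bounded only on average. On rare matrices it is exponentially large, and those matrices dominate any sum of such polynomials.

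We handle this by viewing polynomials as coins whose "probabilities" may lie outside $[0,1]$. A Chebyshev polynomial of degree $d$ stays bounded on an interval of length about $d^2$, while still resolving small values of $y$. By Markov's inequality it leaves the bounded range with probability $O(d^{-2})$. When it does, the *logarithm* of the resulting blow-up is nearly linear in $d$. So the expected logarithm of the blow-up tends to zero as $d$ grows. This is enough for majority voting to suppress errors faster than the blow-up accumulates.

We borrow several ideas:

- Making the oracle less accurate on frequently asked queries comes from Bogdanov and Trevisan's work on NP [BT], which extends [FF].
- The estimator in Section 3 is a form of amplitude estimation [BHMT].
- Randomly shifted rounding appears in [SZ].
- Our cost of a signed coin is the negativity used in quasiprobability simulation [PWB].

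## 2. The general theorem

Logarithms are to base 2.

A *counting function* has the form $g(u)/2^{\operatorname{poly}(|u|)}$, where $g\in\mathsf{GapP}^{\mathsf{PH}}$. We use four standard facts.

1. Counting functions include all efficiently computable dyadic-valued functions. They are closed under efficient substitution, subtraction, uniform exponential-size sums and uniform polynomial-size products [FFK].
2. Counting functions can be evaluated exactly in $\mathsf{FP}^{\#\mathsf P}$, because $\mathsf{PP}^{\mathsf{PH}}\subseteq\mathsf P^{\mathsf{PP}}$ [Toda].
3. Every function in $\#\mathsf P^{\mathsf{PH}}$ can be approximated efficiently and deterministically to within any fixed factor greater than 1 [St].
4. $\mathsf{PP}^{\mathsf{BPP}^A}=\mathsf{PP}^A$ for every oracle $A$ [KSTT].

A *mass function* is a counting function $f(w,z)\ge0$, with $z\in\{0,1\}^{|w|}$, such that $\sum_zf(w,z)\le1$ for every $w$. A *query* is a pair $(u,z)$ with $u=(w,1^k)$, and we write $f(u,z)=f(w,z)$.

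An *$\ell_1$-oracle for $f$* is a dyadic-valued function $O$ such that

$$\sum_z|O(u,z)-f(u,z)|\le 1/k\qquad\text{for every }u=(w,1^k).$$

A *reduction from $\Pi$ to $f$* must solve $\Pi$ with every $\ell_1$-oracle for $f$. It reads as many digits of each answer as it wishes. We may assume that it is clocked and never repeats a query.

For example, $f(w,z)$ may be the probability that the quantum circuit $w$ outputs $z$. Applying Fact 3 to a classical sampler that has small total variation error on all circuits gives an $\ell_1$-oracle for $f$. This is the information that the standard hardness arguments extract from a sampler.

Call a reduction *tame* if there are efficiently computable powers of two $s_x(u,z)>0$, with $\sum_zs_x(u,z)\le1$, such that for every string $x$ and every $\ell_1$-oracle,

$$\mathbb E\sum_{(u,z)\text{ asked}}\frac{f(u,z)}{s_x(u,z)}\le\operatorname{poly}(|x|).\tag{2}$$

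**Lemma 6.** *Every nonadaptive reduction is tame.*

*Proof.* Suppose the reduction uses $c$ random bits on input $x$. Let $N(u,z)$ be the number of random strings on which it asks $(u,z)$, and let $N(u)=\sum_zN(u,z)$. By nonadaptivity these numbers do not depend on the oracle, and they are $\#\mathsf P^{\mathsf{PH}}$ functions. Put

$$\nu(u,z)=\tfrac12\big(N(u,z)/N(u)+2^{-|z|}\big),$$

with $0/0=0$. By Fact 3 we can efficiently compute a power of two $s_x(u,z)\in[\nu/4,\nu]$. Then $\sum_zs_x(u,z)\le1$, and the left side of (2) is

$$2^{-c}\sum_{u,z}N(u,z)\frac{f(u,z)}{s_x(u,z)}\le8\cdot2^{-c}\sum_uN(u)\sum_zf(u,z).$$

This is at most eight times the expected number of queries. ∎

**Theorem 7 (main theorem).** *Let $\Pi$ have a tame constant-round reduction to a mass function. Then $\mathsf{PP}^L\subseteq\mathsf{BPP}^{\#\mathsf P}$ for every language $L$ that reduces to $\Pi$. In particular, if $\Pi$ is #P-hard, then $\mathsf{CH}=\mathsf{BPP}^{\#\mathsf P}$.*

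Sections 3–5 prove this theorem.

## 3. Signed coins

A *signed coin* with parameter $a\in\mathbb R$ gives heads with weight $a$ and tails with weight $1-a$. Its *cost* is

$$\|a\|=|a|+|1-a|=\max(1,|1-2a|).$$

It is *proper* if $a\in[0,1]$, which is equivalent to having cost 1.

A *signed procedure* is an efficient deterministic procedure that may toss signed coins. The parameter of each coin must be a counting function of the input and the earlier outcomes. The weight of a branch is the product of the weights of its outcomes.

The weights of all branches sum to 1. By Fact 1, the total weight $v$ of the accepting branches is a counting function of the input. The *absolute weight* of a set of branches is the sum of the absolute values of their weights. The cost $\|v\|$ is at most the absolute weight of all branches.

We next describe a signed procedure that measures a number $y\ge0$ given by a counting function.

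**The meter.** Fix $K\ge1$, $\kappa\in(0,1]$, and a power of two $J\ge24K^2/\kappa$. Given $d=2^p$ and an integer $D\ge1$, put

$$N=\lceil2J^2\kappa^{-2}(D+p+1)\rceil,\qquad a_0=\frac{y}{Jd^2},\qquad a_{i+1}=4a_i(1-a_i).$$

Toss each of the coins $a_0,\dots,a_p$ exactly $N$ times. If any of them has a fraction of heads greater than $2K/J$, *abort*. Otherwise output $\tilde y$, defined as $J$ times the fraction of heads of $a_p$.

Each $a_i$ is an integer polynomial in $a_0$ of degree $2^i\le d$, and its coefficients can be computed in time $\operatorname{poly}(d)$. So the meter is a signed procedure when its parameters are polynomially bounded.

Call an outcome *faithful* if it is an output with $|\tilde y-y|\le\kappa$, or if it is an abort and $y>K$.

**Lemma 8.** *(a) If $y\le Jd^2$, then all the coins are proper, and the outcome is faithful with probability at least $1-2^{-D}$.*

*(b) If $y\le2^T$ with $T\ge0$, then the absolute weight of all branches is at most $2^{2(T+2)Nd}$.*

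*Proof.* (a) Write $a_0=\sin^2\phi$ with $\phi\in[0,\pi/2]$. Then $a_i=\sin^2(2^i\phi)\in[0,1]$. By Hoeffding's inequality, all $p+1$ empirical fractions are within $\kappa/(2J)$ of their means, except with probability

$$2(p+1)e^{-(D+p+1)}\le2^{-D}.$$

Assume that they are.

Put $\lambda=y/J=d^2\sin^2\phi$. Since $a_{i+1}\le4a_i$, every $a_i$ is at most $\lambda$. So the meter does not abort if $y\le K$.

Now suppose that it does not abort. Then every $a_i\le3K/J\le1/2$. This gives $\phi\le\pi/4$. Moreover, if $i<p$ and $2^i\phi\le\pi/4$, then $2^{i+1}\phi\le\pi/2$, and $a_{i+1}\le1/2$ forces $2^{i+1}\phi\le\pi/4$. Hence $\sqrt\lambda\le d\phi\le\pi/4$, and

$$a_p\ge\sin^2\sqrt\lambda\ge\lambda-\lambda^2/3\ge\lambda/2.$$

It follows that $y\le6K$, and then that

$$0\le y-Ja_p\le \frac{y^2}{3J}\le\frac{12K^2}J\le\frac\kappa2.$$

Therefore $|\tilde y-y|\le\kappa$.

(b) The identity $1-2a_{i+1}=2(1-2a_i)^2-1$ gives $\|a_{i+1}\|\le2\|a_i\|^2$. Thus

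$$2\|a_i\|\le(2\|a_0\|)^{2^i}\le2^{(T+2)2^i}.$$

The absolute weight of all branches is $\prod_i\|a_i\|^N$, and $\sum_{i\le p}2^i\le2d$. ∎

## 4. From a reduction to a nearly proper coin

For a real number $v$, put $\bar v=|v|/\|v\|\in[0,1]$. Note that $1-\bar v=|1-v|/\|v\|$.

**Proposition 9.** *Let $\Pi$ have a tame $r$-round reduction to a mass function, where $r$ is constant. There is a counting function $v=v(x,1^t,\sigma)$, with a seed $\sigma$ of length $\operatorname{poly}(|x|,t)$, such that for all $x$ and $t\ge1$:*

*(i) $\log\|v\|\le\operatorname{poly}(|x|,t)$ for every $\sigma$;*

*(ii) $\mathbb E_\sigma\log\|v\|\le1/t$;*

*(iii) if $x$ satisfies the promise, then $|\mathbb E_\sigma\bar v-\Pi(x)|\le3/20$.*

*Proof.* Let $R$ be the reduction. By parallel repetition, which preserves tameness, assume that its error is at most $1/20$.

Fix $x$. Call a query *short* if $R(x)$ has time to write it. For a short query, write $s=s_x(u,z)$ and $y=f(u,z)/s$.

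Choose a power of two $T=\operatorname{poly}(|x|)$ that bounds the running time of $R$, the expectation in (2), and $\log(1/s)$ for all short queries. Then $R$ asks at most $T$ queries, and each has $k\le T$ and $y\le2^T$. Since $\sum_zs_x(u,z)\le1$, we have:

> (∗) Suppose an oracle answers each short query by $sc$ for some dyadic $c$ with $|c-y|\le1/T$, and answers all other queries exactly. Then it is an $\ell_1$-oracle.

Set
$$K=20T,\qquad\eta=\frac1{2T},\qquad\kappa=\frac\eta{64T},$$
and let $J$ be the least power of two that is at least $24K^2/\kappa$.

**Rounding.** A *shift* is one of the $64T$ numbers $\theta\in\{0,\kappa,\dots,\eta-\kappa\}$. Let $\lceil y\rceil_\theta$ be the least element of $\theta+\eta\mathbb Z$ that is at least $y$.

Call $c$ *plausible* for $(y,\theta)$ if $c=\lceil y'\rceil_\theta$ for some $y'$ with $|y'-y|\le\kappa$. Every plausible value is within $1/T$ of $y$. There is exactly one plausible value unless $\theta+\eta\mathbb Z$ meets $[y-\kappa,y+\kappa)$, in which case there are two. This happens for exactly two shifts. Hence

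$$\sum_c\Pr_\theta[c\text{ is plausible for }(y,\theta)]=1+\frac1{32T}.\tag{3}$$

**The procedure.** The seed $\sigma$ consists of a random string $\rho$ for $R$ and independent uniform shifts $\theta_1,\dots,\theta_T$. Run $R(x)$ on $\rho$. If its $i$-th query occurs in round $j$, run the meter on that query's value $y$, with parameters $(d_j,D_j)$. If the meter aborts, halt and reject. Otherwise answer $s\lceil\tilde y\rceil_{\theta_i}$. Let $v$ be the total weight of the accepting branches.

To choose the parameters, put $\tau=1/(60rt)$ and $S_{r+1}=0$. For $j=r,\dots,1$, define

$$D_j=S_{j+1}+\lceil\log(T/\tau)\rceil,\qquad S_j=S_{j+1}+2T(T+2)N_jd_j.$$

Here $N_j$ is the meter's value of $N$, and $d_j$ is the least power of two for which

$$S_j\le\tau d_j^2.\tag{4}$$

Such a $d_j$ exists and is polynomial in $T$, $1/\tau$ and $S_{j+1}$, because $N_j$ grows only logarithmically with $d_j$. As $r$ is constant, all parameters are polynomial in $|x|$ and $t$.

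By Lemma 8(b), rounds $j,\dots,r$ have absolute weight at most $2^{S_j}$, whatever happened earlier. Taking $j=1$ proves (i).

**Large queries are unlikely.** Fix a seed. Call a sequence of answers *plausible* if each answer is $s$ times a plausible value for its query and shift. Let $j^*$ be the least $j$ such that some plausible sequence of answers to rounds $1,\dots,j-1$ leads to a round-$j$ query with $y>Jd_j^2$. If there is no such $j$, put $j^*=r+1$. We claim that

$$\Pr_\sigma[j^*=j]\le d_j^{-2}\qquad(1\le j\le r).\tag{5}$$

Let $O^*$ be the random oracle that answers each short query independently, giving $sc$ with probability proportional to the $c$-th term of (3), and answers other queries exactly. By (∗), it is always an $\ell_1$-oracle.

Fix $\rho$ and a sequence of answers to the first $j-1$ rounds. These determine the queries, which are distinct and use independent shifts. So the probability over the shifts that the sequence is plausible is at most $(1+1/(32T))^T\le2$ times the probability that $O^*$ gives that sequence.

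Sum over the sequences that lead to a query with $y>Jd_j^2$, and average over $\rho$. By (2) and Markov's inequality, the result is at most $2T/(Jd_j^2)\le d_j^{-2}$. This proves (5).

**Proof of (ii).** Fix a seed, and let $j<j^*$. A branch whose meters were all faithful before round $j$ has either halted or given plausible answers. So all its coins up to and including round $j$ are proper.

By Lemma 8(a), the branches whose first unfaithful meter is in round $j$ therefore have absolute weight at most

$$T\,2^{-D_j}\,2^{S_{j+1}}\le\tau.\tag{6}$$

The remaining branches use only proper coins before round $j^*$, so their absolute weight is at most $2^{S_{j^*}}$. Hence $\|v\|\le2^{S_{j^*}}+r\tau$, and $\log\|v\|\le S_{j^*}+2r\tau$. By (4) and (5),

$$\mathbb E\log\|v\|\le2r\tau+\sum_{j=1}^rS_j/d_j^2\le3r\tau\le1/t.$$

**Proof of (iii).** The *ideal run* for a seed answers the $i$-th query by $s\lceil y\rceil_{\theta_i}$. Queries are never repeated, so this run is distributed as a run of $R$ with an oracle that picks an independent shift for each short query. By (∗), every such oracle is an $\ell_1$-oracle. Thus the ideal run

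- gives the wrong output with probability at most $1/20$;
- contains a query with $y>K$ with probability at most $1/20$, by (2);
- contains a query with two plausible values with probability at most $1/32$.

Suppose none of these occurs. Then the ideal answers form the only plausible sequence, and $j^*=r+1$ because $K\le J$. Every branch whose meters are all faithful follows the ideal run and outputs $\Pi(x)$.

By (6), the wrong output has absolute weight at most $r\tau\le1/60$. Since $\|v\|\ge1$, this gives $|\bar v-\Pi(x)|\le1/60$. Finally,
$$\tfrac1{20}+\tfrac1{20}+\tfrac1{32}+\tfrac1{60}<\tfrac3{20}.\qquad∎$$

## 5. The collapse

The reduction from $L$ to $\Pi$ is adaptive and may ask queries outside the promise. We can handle this because Proposition 9(ii) holds for *every* $x$, and because $t$ can be chosen after that reduction is fixed.

**Proposition 10.** *Let $\Pi$ be as in Proposition 9, and let $L$ reduce to $\Pi$. There is a counting function $F(\xi,1^\ell,\zeta)$ such that, with probability at least $0.9$ over $\zeta\in\{0,1\}^{\operatorname{poly}(\ell)}$,*

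$$|F(\xi,1^\ell,\zeta)-L(\xi)|\le2^{-4\ell}\qquad\text{for all }|\xi|\le\ell.$$

*Proof.* Let $M$ be the reduction from $L$ to $\Pi$. Assume that it has error at most $1/20$ and never repeats a query. Let $Q\ge\ell$ be a power of two, polynomial in $\ell$, that bounds its running time on inputs of length at most $\ell$. Put

$$\Delta=\frac1{128Q},\qquad h=10\ell+101,\qquad t=\frac{2hQ}{\Delta^2}.$$

**Inner seeds.** Draw independent seeds $\sigma_1,\dots,\sigma_m$, and write $v_i(x)=v(x,1^t,\sigma_i)$. For shorter $x$, use a prefix of each seed. Put

$$B(x)=\prod_{i=1}^m\|v_i(x)\|,\qquad\mu(x)=\frac1m\sum_{i=1}^m\bar v_i(x).$$

The variables $\log\|v_i(x)\|$ are nonnegative and bounded by $\operatorname{poly}(Q,t)$, and their mean is at most $1/t$. Apply Hoeffding's inequality to them and to the $\bar v_i(x)$, and take a union bound over $x$. If $m$ is a sufficiently large polynomial in $Q$ and $t$, then with probability at least $0.95$, all $x$ with $|x|\le Q$ satisfy

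$$B(x)\le2^{2m/t},\qquad\text{and}\qquad|\mu(x)-\Pi(x)|\le\tfrac15\ \text{ if $x$ satisfies the promise}.\tag{7}$$

Fix such seeds.

**Votes.** A *threshold* is one of the $32Q$ numbers $\beta=\frac14+2i\Delta$ with $0\le i<32Q$. All thresholds lie in $[\frac14,\frac34]$.

The *vote* on $(x,\beta)$ tosses the coins $v_1(x),\dots,v_m(x)$, and answers 1 if there are at least $\beta m$ heads. Its *ideal answer* is 1 if $\mu(x)\ge\beta$, and 0 otherwise. Call the vote *clear* if $|\mu(x)-\beta|\ge\Delta$.

The absolute weight of any set of outcomes equals $B(x)$ times its probability under the proper coins $\bar v_i(x)$. By Hoeffding's inequality, the non-ideal answer to a clear vote has absolute weight at most

$$B(x)\,e^{-2\Delta^2m}.\tag{8}$$

**Outer seeds.** An *outer seed* consists of a random string for $M$ and independent uniform thresholds $\beta_1,\dots,\beta_Q$. Its ideal run on $\xi$ gives the $j$-th query $x$ the ideal answer for $(x,\beta_j)$.

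This run is distributed as a run of $M$ with the random language $\{x:\mu(x)\ge\beta_x\}$, where the thresholds $\beta_x$ are independent. By (7), that language agrees with $\Pi$ on all promised inputs of length at most $Q$. So the ideal run errs with probability at most $1/20$.

For each $x$, at most one threshold gives an unclear vote. So the ideal run contains an unclear vote with probability at most $Q/(32Q)=1/32$.

Call an outer seed *good for $\xi$* if its ideal run is correct and has only clear votes. This has probability greater than $0.9$. Draw $h$ independent outer seeds. Except with probability $2^{\ell+1}e^{-0.32h}<0.05$, a majority of them are good for each $\xi$ with $|\xi|\le\ell$. The string $\zeta$ consists of all the inner and outer seeds.

**The procedure.** Run $M(\xi)$ once for each outer seed, answer its queries by votes, and output the majority of the $h$ results. Let $F$ be the total weight of the accepting branches.

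A branch with the wrong output must depart from the ideal run for some good seed. Its first departure in that run is a non-ideal answer to a clear vote. There are at most $hQ$ positions for this departure, and at most $hQ$ votes in total. By (7) and (8),

$$|F-L(\xi)|\le hQ\cdot2^{2mhQ/t}\,e^{-2\Delta^2m}\le hQ\,e^{-\Delta^2m}.$$

This is at most $2^{-4\ell}$ when the polynomial $m$ is large enough. ∎

*Proof of Theorem 7.* Consider a $\mathsf{PP}^L$ machine that, on a given input, uses $\ell\ge2$ random bits and asks at most $\ell$ queries, each of length at most $\ell$. Draw $\zeta$, and replace each query $\xi$ by a toss of the signed coin $F(\xi,1^\ell,\zeta)$.

Suppose $\zeta$ satisfies the conclusion of Proposition 10. For each random string of the machine, the branches containing a wrong answer have absolute weight at most

$$\ell\,2^{-4\ell}(1+2^{1-4\ell})^\ell\le2^{-\ell-2}.$$

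So the accepting weight, summed over all $2^\ell$ random strings, is within $1/4$ of the true number of accepting strings. This sum is a counting function of the input and $\zeta$. By Fact 2 we can compute it with a #P oracle and round it. Hence $\mathsf{PP}^L\subseteq\mathsf{BPP}^{\#\mathsf P}$.

If $\Pi$ is #P-hard, take $L$ to be PP-complete. This gives $\mathsf{PP}^{\mathsf{PP}}\subseteq\mathsf{BPP}^{\#\mathsf P}$. If one level of $\mathsf{CH}$ lies in $\mathsf{BPP}^{\#\mathsf P}$, then by Fact 4 the next level lies in

$$\mathsf{PP}^{\mathsf{BPP}^{\#\mathsf P}}=\mathsf{PP}^{\mathsf{PP}}\subseteq\mathsf{BPP}^{\#\mathsf P}.$$

Induction gives $\mathsf{CH}\subseteq\mathsf{BPP}^{\#\mathsf P}$. The reverse inclusion is immediate. ∎

## 6. Applications

### 6.1 Average-case estimation

Let $\gamma_w$ be distributions on $\{0,1\}^{|w|}$. Suppose we can efficiently compute numbers $\pi_w(z)$, each zero or a power of two, with $\gamma_w/4\le\pi_w\le\gamma_w$. Let $g(w,z)\ge0$ be a counting function with $\mathbb E_{z\sim\gamma_w}g\le1$. Then $f=\pi g$ is a mass function.

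Given an $\ell_1$-oracle for $f$, truncate its answers to $k+|z|$ binary places. The $\ell_1$ error is then at most $2/k$. Dividing by $\pi_w(z)$ gives a one-query estimate $\hat g$ with

$$\mathbb E_{z\sim\gamma_w}|\hat g-g|\le8/k.\tag{9}$$

Smoothness implies tameness in this setting. Suppose that only polynomially many $u$ can occur, and that each $(u,z)$ is asked with probability at most $\operatorname{poly}(|x|)\gamma_w(z)$. Take $s_x(u,z)=\frac12\max(\pi_w(z),2^{-|z|})$. Then $f/s_x\le2g$, and (2) follows.

*Proof of Theorem 3.* Let $z$ encode the circuit $C$. Fact 3 supplies $\pi$. By the sum-over-paths formula, $p(C)$ is approximated to any exponential accuracy by a nonnegative counting function [FR]. Let $g$ be $2^n$ times this function, divided by a polynomially bounded power of two so that $\mathbb Eg\le1$.

By (9) and Markov's inequality, one query with a polynomially larger accuracy parameter solves the estimation problem. So a reduction of type (a) or (b) gives a constant-round reduction to $f$. It is tame by Lemma 6 or by smoothness, and Theorem 7 applies. ∎

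### 6.2 Gaussian permanents

As usual, an oracle receives its matrix in finite precision. Let $Z$ be obtained from $X$ by truncating real and imaginary parts towards zero to $b$ binary places, and clipping them to $[-b,b]$. Here $b$ is any sufficiently large polynomially bounded precision; $b=O(\log(2nk))$ already suffices. The oracle sees $Z$, and smoothness refers to the law $\gamma$ of $Z$. The test in Theorem 5 is likewise applied to $Z$.

The entries of $Z$ are independent and centered, with variance at most 1. Hence $\mathbb E\operatorname{Per}Z=0$ and $\mathbb E|\operatorname{Per}Z|^2\le n!$. Replacing one row at a time gives

$$\big(\mathbb E|\operatorname{Per}X-\operatorname{Per}Z|^2\big)^{1/2}=O(n2^{-b})\sqrt{n!}.\tag{10}$$

Each $\gamma(Z)$ is a product of one-dimensional Gaussian integrals, so a suitable $\pi(Z)$ can be computed in polynomial time.

*Proof of Theorem 1.* Let $V$ be the power of two in $[\sqrt{n!},2\sqrt{n!})$, and put $Y=\operatorname{Per}(Z)/V$. For $\omega\in\{1,\mathrm i,-1,-\mathrm i\}$, let

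$$g_\omega=\tfrac12|Y+\omega|^2.$$

These are nonnegative counting functions with mean at most 1, and $Y=\frac12\sum_\omega\omega g_\omega$. Let $w$ encode $(n,b,\omega)$, and form $f$ as in Section 6.1.

By (9) and (10), four parallel queries with accuracy parameter $k'$ estimate $\operatorname{Per}X$ with mean absolute error

$$O(1/k'+n2^{-b})\sqrt{n!}.$$

By (1), there is an $\varepsilon=\Omega((nk)^{-1/2})$ such that $|\operatorname{Per}X|\ge\varepsilon\sqrt{n!}$ except with probability $1/(2k)$. Take $k'$ and $2^b$ at least a sufficiently large polynomial in $n$ and $k$. By Markov's inequality, the error is then at most $\varepsilon\sqrt{n!}/k$ except with probability $1/(2k)$.

Thus every $\ell_1$-oracle for $f$ yields a GPE oracle. A reduction of type (a) or (b) becomes a constant-round reduction to $f$. It is tame by Lemma 6 or by Section 6.1, and Theorem 7 applies. ∎

*Proof of Corollary 2.* Let $A$ be a $q\times q$ zero-one matrix, and put $n=3q$. The direct sum of $A$ and a $2q\times2q$ all-ones matrix has permanent $(2q)!\operatorname{Per}A$. For large $q$ we have $(2q)!>2^{n+1}\sqrt{n!}$. So the estimate determines $\operatorname{Per}A$, which is #P-hard to compute. Apply Theorem 1. ∎

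### 6.3 The precision threshold

*Proof of Theorem 4.* (a) We follow [BDFH]. Assume $\alpha\le1$. Given a $q\times q$ zero-one matrix $A$ with $q$ large, put $n=\lceil q^{2/\alpha}\rceil$ and $\delta=1/(100q^3)$. Draw $X$, let $X'$ be its lower-right $(n-q)\times(n-q)$ block, and put $X_j=X+j\delta(A\oplus0)$.

The permanent of $X_j$ has degree at most $q$ in $j$. Its $q$-th finite difference is

$$\sum_{j=0}^q(-1)^{q-j}\binom qj\operatorname{Per}X_j=q!\,\delta^q\operatorname{Per}A\,\operatorname{Per}X'.$$

Each $X_j$ is within total variation distance $\|j\delta A\|_F\le1/(100q)$ of a standard Gaussian matrix. Query $X_0,\dots,X_q$ and $X'$. With probability at least $0.9$, all of the following hold:

- every answer has relative error at most $e^{-q^2/2}$;
- every $|\operatorname{Per}X_j|\le n\sqrt{n!}$, by Chebyshev's inequality;
- $|\operatorname{Per}X'|\ge\sqrt{(n-q)!}/n$, by (1).

Solving for $\operatorname{Per}A$ then gives error at most $n^{O(q)}e^{-q^2/2}<1/2$.

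(b) Fix a small $a>0$. An oracle of the assumed accuracy is obtained from a GPE oracle by taking $k=O(2^{n^a})$. Pad each instance $x$ of the promise problem to length $2^{|x|^{O(a)}}\operatorname{poly}(|x|)$, so that the reduction has time to write $k$ in unary. The padded problem has a polynomial-time nonadaptive reduction to GPE. By the proof of Theorem 1, Proposition 9 applies to it.

On inputs of length $\ell$, a PP-complete language reduces to the padded problem in time $Q=2^{\ell^{O(a)}}\operatorname{poly}(\ell)$. Every parameter in Section 5 is polynomial in $Q$. That argument therefore decides each language in $\mathsf{PP}^{\mathsf{PP}}$ in randomized time $2^{O(\ell^{Ca})}$ with a #P oracle, where $C$ does not depend on $a$. Choose $a<c/C$. ∎

### 6.4 Machines that depend on the oracle

The statement of PGC allows the machine to depend on the oracle. This freedom does not help nonadaptive machines.

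**Proposition 11.** *Assume $\mathsf{CH}\ne\mathsf{BPP}^{\#\mathsf P}$, and let $\Pi$ be #P-hard. There is a single GPE oracle with which no efficient randomized nonadaptive machine solves $\Pi$.*

*Proof.* A GPE oracle is an independent choice of a valid finite table for each pair $(n,k)$. Enumerate the clocked nonadaptive machines, together with their $\mathsf{PH}$ oracles.

Suppose finitely many tables have been fixed. The next machine must fail on some promised input, for some GPE oracle extending those tables. Otherwise, hard-wiring the tables would give a reduction that contradicts Theorem 1. This failure depends on only finitely many tables. Fix those tables and continue. At the end, fill any remaining tables with valid choices. ∎

### 6.5 Unrestricted adaptivity

*Proof of Theorem 5.* Let $I(Z,k)\in\{0,1\}$ be the outcome of the test. Let $H=\operatorname{poly}(n,k)$ be a power of two such that $|Y|\le H$ whenever $I=1$. For $\omega\in\{1,\mathrm i\}$, the counting function

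$$G(Z,1^k,\omega)=\tfrac12\big(1+I(Z,k)\operatorname{Re}(\omega Y)/H\big)$$

lies in $[0,1]$ on every input. It therefore defines a mass function: take $w=(Z,1^k,\omega)$ and put mass $G$ on a single string $z$.

Let $\Pi$ be the problem of distinguishing $G\ge\beta+1/j$ from $G\le\beta$, given $(w,\beta,1^j)$. It has a one-query reduction to this mass function.

Any language that agrees with $\Pi$ on the promise lets us compute $Y$, in deterministic polynomial time, to any inverse-polynomial additive accuracy whenever $I=1$. By (1) and (10), this gives a GPE oracle. So PGC implies that, for each such language, some BPP machine uses it to decide a fixed PP-complete language.

In fact one machine works for all such languages. If none did, the argument of Proposition 11, with single answers in place of tables, would construct one such language that defeats every machine. Hence $\Pi$ is #P-hard, and Lemma 6 and Theorem 7 give the collapse. ∎
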